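\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\BA}{\mathbb A}
\newcommand{\TT}{\mathbb T}
\newcommand{\CO}{\mathcal O}
\newcommand{\CA}{\mathcal A}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
\newcommand{\CR}{\mathcal R}
\newcommand{\CS}{\mathcal S}
\newcommand{\CX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bk}{\mathbf k}
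\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\theenumi}{\alph{enumi}}

\begin{document}

\title[Symmetric powers and the Tamagawa number conjecture]{Even symmetric powers of modular forms and the Tamagawa number conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A_g$ be the symmetric $2g$-th power of the motive of a non-CM newform of weight $k$, normalized to have weight zero. We prove the $p$-part of the Tamagawa number conjecture for non-trivial Dirichlet twists of $A_g$ at the critical integers $m$ with $5g+6\le m\le k-1$, and at $1-m$. The prime $p$ and the conductor of the twist must avoid a finite set of primes that does not depend on the twist, and $p$ must satisfy some purely local conditions. The form may have any level and need not be ordinary at $p$. Both inequalities are deduced from congruences between Klingen Eisenstein series and cusp forms, by patching over tame twists.
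\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Let $f$ be a newform of weight $k$ without complex multiplication, and $M_f$ its motive. The adjoint motive, for which Diamond, Flach and Guo \cite{DFG} proved the Tamagawa number conjecture of Bloch and Kato \cite{BK} outside a finite set of primes, is the first of the motives
$$A_g=\Sym^{2g}M_f\otimes(\det M_f)^{-g},\qquad g\ge1.$$
Here we treat the Dirichlet twists of $A_g$ for every $g$, at all critical integers that are not too close to the centre. The Selmer groups in question are not tangent spaces of deformation rings, and we have no Euler system for them. We use Eisenstein congruences to obtain a weak piece of information, namely where the $L$-values can vanish in families of twists. We then turn this into an exact formula by patching over auxiliary primes, in the manner of Taylor and Wiles \cite{TW}.

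\subsection{Earlier work}

The proof in \cite{DFG} identifies $L(A_1,1)$ with a congruence number and the Selmer group with a cotangent space. This is special to the points $s=0$ and $1$. Elsewhere the two inequalities in the conjecture have been approached separately.

Upper bounds for Selmer groups come from Euler systems. Loeffler and Zerbes obtained such bounds at ordinary primes for twists of the symmetric square \cite{LZ1} and for the symmetric cube \cite{LZ2}.

Lower bounds come from the method of Ribet \cite{Ri1}. For the symmetric square, and more generally for standard $L$-functions, the relevant congruences are those between Klingen Eisenstein series and cusp forms; see Dummigan \cite{Du}, Urban \cite{Ur}, Katsurada--Mizumoto \cite{KM} and, for unitary groups, Takeda \cite{Ta}. The main difficulty is to show that the Eisenstein series is not itself divisible by $p$. Skinner and Urban \cite{SU} overcame this for $\GL_2$ by pairing its Fourier coefficients with a CM form, an idea which we borrow. For non-ordinary forms on $\GL_2$ see Castella--Liu--Wan \cite{CLW}.

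For higher symmetric powers, Newton and Thorne proved automorphy \cite{NT1} and the vanishing of the Bloch--Kato Selmer group of $A_g$ itself \cite{NT2}. Hida and Tilouine \cite{HT} related the latter to congruence modules, and Chen \cite{Ch} proved Deligne's conjecture for $k\ge5$. Dummigan and Watkins \cite{DW} tested the Bloch--Kato formula numerically. We know of no proof of that formula in the literature for a non-CM symmetric power of degree four or more.

\subsection{The setting}

For a Dirichlet character $\psi$ and an integer $m$, put $M=A_g\otimes\psi(m)$ and $M^D=M^*(1)$. Thus $L(M,0)=L(m,A_g\otimes\psi)$. If $m\ge1$, then $M$ is critical exactly when $m\le k-1$ and $\psi(-1)=(-1)^{m+g}$.

We use the formulation of the conjecture due to Fontaine and Perrin-Riou \cite{FP}, with coefficients, as in \cite[\S8]{DFG}. Let $\lambda$ be a place of $\bar\QQ$ above a prime $p$ of good reduction which is large compared with the Hodge weights. Let $S$ be a non-empty finite set of primes which contains the bad primes but not $p$, and suppose that $M_\lambda$ is residually irreducible. The $\lambda$-part of the conjecture then says that the quotient of $L^S(M,0)$ by Deligne's period generates the Fitting ideal of the dual of
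$$H^1_S(\QQ,M^D_\lambda/\mathcal M^D_\lambda).$$
Here $\mathcal M^D_\lambda$ is a Galois-stable lattice, and the classes are finite at $p$ and unramified outside $S\cup\{p\}$.

\subsection{The main results}

\begin{theorem}[= Theorem \ref{thm:bk}]\label{thm:main}
Let $f$ be a non-CM newform of weight $k$, and let $g\ge1$ and $5g+6\le m\le k-1$. There exist a finite set $\Sigma$ of primes and a finite set $Z$ of algebraic numbers, none a root of unity, with the following property.

Let $\psi\ne1$ be a Dirichlet character of conductor prime to $\Sigma$ with $\psi(-1)=(-1)^{m+g}$. Let $\lambda$ lie above a prime $p\notin\Sigma$ dividing neither the conductor nor the order of $\psi$. Suppose that
\begin{enumerate}
\item $\psi(\ell)\not\equiv z\bmod\lambda$ for $\ell\in\Sigma$ and $z\in Z$;
\item $\psi^2(q)\not\equiv q^i\bmod\lambda$ for $0<i<2m$, whenever $q$ is a prime at which $\psi$ is ramified and $\psi^2$ is not.
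\end{enumerate}
Then the $\lambda$-part of the Bloch--Kato conjecture holds for $M=A_g\otimes\psi(m)$ and for $M^D$.
\end{theorem}

The point is that $\Sigma$ and $Z$ are chosen before $\psi$, so that no hypothesis refers to the $L$-value or to the Selmer group of the twist. For characters of a fixed odd order the local conditions disappear.

\begin{coro}\label{coro:main}
Let $f$, $g$ and $m$ be as above with $m+g$ even, and let $d>1$ be odd. There is a finite set of primes $\Sigma_d$ such that, for every $\psi$ of order $d$ and conductor prime to $\Sigma_d$, the Bloch--Kato conjecture for $A_g\otimes\psi(m)$ holds at all primes outside $\Sigma_d$ that do not divide the conductor of $\psi$.
\end{coro}

The theorem has three limitations. The set $\Sigma$ is not made explicit. The untwisted motive is excluded. Finally, the critical integers with $1\le m<5g+6$ are not reached, so that nothing is proved about elliptic curves.

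The proof has two parts. In \S\S\ref{sec:eis}--\ref{sec:cong} we attach to $f$ a Siegel cusp form of degree $g$, and form its Klingen series in degree $5g+4$, rather than the customary $g+1$. The additional variables make room for a theta series in the Fourier--Jacobi expansion. A single non-vanishing statement in characteristic zero then controls the divisibility of the Klingen series for all twists at once. The outcome is Theorem~\ref{thm:div}: in the group ring of a tame abelian $p$-extension, the Stickelberger element of $M$ divides a power of the determinant of its Selmer module, times various auxiliary factors.

In \S\ref{sec:patch} we patch these group rings into a power series ring. There unique factorization and the Euler factors in the norm relations determine the exponent, and remove the auxiliary factors. Kurihara \cite{Ku} showed that one inequality for all tame twists carries information about the other. Our choice of primes follows Mazur and Rubin \cite{MR}, and sequences of primes taken along an ultrafilter were used by Sweeting \cite{Sw}.

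We use Arthur's classification \cite{Ar} for symplectic groups. The results on which it was conditional are supplied by \cite{AGI} and \cite{HD}.

\section{Generalities on Galois representations and Selmer groups}
\label{sec:gen}

\subsection{Conventions}

Fix $f$, of level $N$, and $g$ and $m$ as in Theorem~\ref{thm:main}. Put
$$c=2g+2,\qquad r=2c,\qquad \kappa=m+g,$$
so that $m>g+r+1$ and $\kappa>2g+r+1$. Frobenius elements are geometric, and a Dirichlet character $\psi$ is viewed as a Galois character by $\psi(\Frob_\ell)=\psi(\ell)$.

Choose a prime $\ell_0\equiv3\bmod4$ not dividing $N$. Let $K=\QQ(\sqrt{-\ell_0})$, with quadratic character $\eta$. For $1\le i\le g$ choose a Hecke character $\xi_i$ of $K$, trivial on $\BA_\QQ^\times$, of infinity type $(z/\bar z)^{i(k-1)-c}$. Put
$$U_0=\eta^g,\qquad U_i=\Ind_K^\QQ\xi_i\quad(1\le i\le g).$$
Twisting the $\xi_i$ by ring class characters, we arrange that at some inert prime the local components of $U_1,\dots,U_g$ are irreducible and pairwise non-isomorphic.

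In \S\ref{ss:choice} we shall fix some modular forms and an even integer $N_0$, divisible by all primes at which $f$ or some $U_i$ ramifies. A \emph{constant} is a non-zero algebraic number that depends only on these choices. Only finitely many will occur. Throughout, the prime $p$ is \emph{large}. This means that it lies outside a finite set depending only on the same choices, and in particular that $p\nmid N_0$ and all constants are units at $p$.

We identify $\CC$ with $\bar\QQ_p$, compatibly with $\lambda$. Let $\CO$ be the ring of integers of a sufficiently large finite extension of $\QQ_p$, with uniformizer $\varpi$ and residue field $\FF$. Let $W$ be the ring of integers of its maximal unramified extension.

Let $\psi$ have conductor prime to $N_0p$ and satisfy $\psi(-1)=(-1)^\kappa$. Write $S_1$ for the set of primes dividing $N_0$ or this conductor. Let $Q$ be a finite set of primes $q\equiv1\bmod p$ outside $S_1$. For each $q\in Q$ let $\Delta_q$ be a quotient of $(\ZZ/q\ZZ)^\times$ of $p$-power order, and let $\tau_q$ generate the maximal pro-$p$ quotient of inertia at $q$. Put $\Delta=\prod\Delta_q$, let $\chi:G_\QQ\to\Delta\subset\CO[\Delta]^\times$ be the tautological character, and set
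$$S=S_1\cup Q,\qquad\Psi=\psi\chi,\qquad X_q=\chi(\tau_q)-1.$$
Analytic formulas involving $\Psi$ are to be read after applying each character of $\Delta$. A quantity is \emph{bounded} if it is bounded in terms of $\#Q$ when $p$ and $\psi$ are fixed.

\subsection{Galois representations}

Let $\rho_f$ be the $\lambda$-adic representation of $f$, and $V$ a stable lattice in the realization of $A_g$. We also write $U_i$ for a lattice in the realization of $U_i$. Let $\CL$ be the following list of lattices:
\begin{align*}
V_i&=V\otimes\psi^{-1}(i-m)&&(1\le i\le r),\\
C_i&=U_i\otimes\psi^{-1}(1+c-m)&&(0\le i\le g),\\
D_j&=\psi^{-2}(j-2m)&&(2\le j\le 2r).
\end{align*}
Thus $V_1$ is a lattice in $M^D_\lambda$. Put $e_L=2$ for $L=D_j$ and $e_L=1$ otherwise. We write $\bar L=L/\varpi L$, and $\omega$ for the mod $p$ cyclotomic character.

\begin{lemma}\label{lem:list}
Let $L\in\CL$.
\begin{enumerate}
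\item In a suitable basis, $\rho_f(G_{K^{\ab}})$ contains $\SL_2(\ZZ_p)$.
\item $\bar L$ is absolutely irreducible. On inertia at $p$, the determinants of $\bar L$ and $\bar L^*(1)$ differ from $1$ and $\omega$.
\item The tangent space of $L$ has dimension at most the rank of $L^+$, with equality for $L=V_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{Ri2} the image of $\rho_f$ contains $\SL_2(\ZZ_p)$, which is a perfect group. This gives (a) and the irreducibility of $\bar V_i$. The rest of (b) is read off from the Hodge--Tate weights, since all the Tate twists are negative and $p$ is large. For $V_i$ the tangent space has dimension $g$, while $V_i^+$ has rank $g$ for odd $i$ and $g+1$ for even $i$. For $C_i$ with $i\ge1$ both numbers are $1$, and in the remaining cases the tangent space is zero.
\end{proof}

\subsection{Selmer modules over group rings}

Let $Y$ be a finite $\CO[\Delta]$-module, on which $G_\QQ$ acts by $\chi^{-e_L}$. We write $H^1_S(L\otimes Y)$ for the group of classes that are unramified outside $S\cup\{p\}$ and finite at $p$. As in \cite[\S7.1]{DFG}, a class is finite if the corresponding extension is a subquotient of a lattice in a crystalline representation with weights in a fixed Fontaine--Laffaille range. This condition is compatible with duality, and in the limit it agrees with that of Bloch and Kato \cite[\S4]{BK}. Passing to the limit, let
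$$\CX_Q(L)=H^1_S(L\otimes\CO[\Delta]^\vee)^\vee,$$
and let $\fa_Q(L)$ be its Fitting ideal over $\CO[\Delta]$, which we also regard as an ideal of $W[\Delta]$. For a prime $q\notin S\cup\{p\}$ put
$$P_q(L)=\det\bigl(1-\Frob_q\mid L^*(1)\otimes\chi^{e_L}\bigr)\in\CO[\Delta].$$
Note that $P_q(V_1)$ and $P_q(C_i)$ are the inverses of the Euler factors at $q$ of $L(m,A_g\otimes\Psi)$ and $L(m-c,U_i\otimes\Psi)$.

\begin{lemma}\label{lem:sel}
Let $L\in\CL$.
\begin{enumerate}
\item $H^1_S(L\otimes Y)=\Hom_{\CO[\Delta]}(\CX_Q(L),Y)$.
\item The image of $\fa_{Q\cup\{q\}}(L)$ in $\CO[\Delta]$ contains $P_q(L)\fa_Q(L)$.
\item The ideal $\fa_Q(V_1)$ is principal, and for $L=V_1$ the inclusion in (b) is an equality.
\end{enumerate}
\end{lemma}

\begin{proof}
The module $\bar L$ has no invariants, and the category defining the condition at $p$ is closed under subobjects. So $Y\mapsto H^1_S(L\otimes Y)$ is left exact, which gives (a). For $B=L\otimes\CO[\Delta]^\vee$ there is an exact sequence
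$$0\to H^1_S(B)\to H^1_{S\cup\{q\}}(B)\to B(-1)^{\Frob_q=1}.$$
The dual of the last term has Fitting ideal $(P_q(L))$, and (b) follows.

For (c), put $B=V_1^*(1)\otimes\chi$, a free $\CO[\Delta]$-module. Let $C_S$ be its Selmer complex, with the zero local condition at $S$ and the Fontaine--Laffaille complex $[\mathrm{Fil}^0D\to D]$ at $p$. It is perfect, and $H^2(C_S)=\CX_Q(V_1)$ by Poitou--Tate duality. Neither $\bar V_1$ nor $\bar V_1^*(1)$ has invariants, so $C_S$ is represented by free modules in degrees $1$ and $2$. Their ranks are equal by Lemma~\ref{lem:list}(c). Hence $\CX_Q(V_1)$ has a square presentation. Finally, $C_{S\cup\{q\}}$ is an extension of $C_S$ by the complex $1-\Frob_q:B\to B$, and determinants multiply.
\end{proof}

\subsection{The abelian examples}

\begin{lemma}\label{lem:dir}
Let $2\le j<p$. Let $D$ be a fundamental discriminant or $1$, with character $\chi_D$, and let $\Psi'$ be $\Psi$ or $\Psi^2$. If $\Psi'\chi_D(-1)=(-1)^j$, then
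$$|D|^{j-1/2}\pi^{-j}L^S(j,\Psi'\chi_D)\in W[\Delta].$$
\end{lemma}

\begin{proof}
Let $n$ be a modulus for $\Psi'\chi_D$ whose prime factors are those in $S$ and those of $D$, with $p^2\nmid n$. The $L$-value is
$$\tfrac12\sum_{a\in(\ZZ/n\ZZ)^\times}\Psi'\chi_D(a)\sum_{b\in a+n\ZZ}b^{-j}.$$
Put $\zeta=e^{2\pi ia/n}$. The inner sum is $(2\pi i/n)^j/(j-1)!$ times a fixed element of $\ZZ[x,(1-x)^{-1}]$ evaluated at $\zeta$. As $n$ is not a power of $p$, the number $1-\zeta$ is a unit at $p$. This settles the case $p\nmid D$. If $p\mid D$, sum first over the $a$ in a given class modulo $n/p$. Inertia at $p$ acts on the resulting cyclotomic integer by its quadratic character. The sum therefore lies in $\sqrt p\,\ZZ_p^{\rm ur}$, which is what is needed.
\end{proof}

We shall use the Bloch--Kato conjecture for the motives $U_i$. For many Hecke characters this goes back to Guo \cite{Gu} and Han \cite{Han}. We indicate how the form we need follows from the literature.

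\begin{prop}\label{prop:cm}
For $0\le i\le g$ there is a number $\Omega_i\in\CC^\times$, independent of $p$, $\psi$ and $Q$, such that
$$\Theta_{i,Q}=L^S(m-c,U_i\otimes\Psi)/\Omega_i$$
lies in $W[\Delta]$. Its image under any character of $\Delta$ is a non-zero algebraic number which generates the image of $\fa_Q(C_i)$.
\end{prop}

\begin{proof}
The values lie in the region of absolute convergence, so they are non-zero. For $i=0$ the proposition follows from Lemma~\ref{lem:dir} and the theorem of Huber and Kings \cite{HK}.

For $i\ge1$ we are concerned with a critical value of a CM newform $h$. The part of its Dirichlet series supported on a class modulo $n$ is a $\ZZ[1/n,\mu_n]$-linear combination of modular symbols of $h$, up to a fixed factor. This gives the integrality.

Now fix a character of $\Delta$, and put $L=U_i\otimes\Psi^{-1}(1+c-m)$. Johnson-Leung and Kings \cite[Thm.~5.2]{JK}, extending Rubin's theorem, show that elliptic units give a basis for the determinant of the Iwasawa cohomology of the $\ZZ_p^2$-extension of $K$. Their theorem holds for every $p$ and every character of finite order. Specialize it as in \cite{BF}. This gives a class $z\in H^1(\ZZ[1/Sp],L)$ which, if it is not torsion, defines a basis of $\det^{-1}R\Gamma(\ZZ[1/Sp],L)$. By Kato's reciprocity laws \cite[Prop.~15.9, (15.16.1), Thm.~12.5(1)]{Ka},
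$$\exp^*(z)=\text{unit}\cdot L^{S\cup\{p\}}(m-c,U_i\otimes\Psi)\,\Omega_i^{-1}\,\omega_h.$$
Here $\omega_h$ is a fixed basis of the relevant step of the Hodge filtration, and the unramified character $\Psi$ has been trivialized over $W$. For large $p$, the vector $\omega_h$ spans the corresponding Fontaine--Laffaille lattice. By \cite[Thm.~4.1]{BK}, the map $\exp^*$ then carries $\det^{-1}R\Gamma_{/f}(\QQ_p,L)$ to the span of $L_p(m-c,U_i\otimes\Psi)^{-1}\omega_h$.

It follows that the fibre of $R\Gamma(\ZZ[1/Sp],L)\to R\Gamma_{/f}(\QQ_p,L)$ has finite cohomology, with Euler characteristic $L^S(m-c,U_i\otimes\Psi)/\Omega_i$. Its only cohomology group is $H^1_S(L\otimes\QQ_p/\ZZ_p)$, in degree $2$.
\end{proof}

We put $\Theta^{\ab}_Q=\prod_{i=0}^g\Theta_{i,Q}$. We also recall Soul\'e's theorem \cite{So}: the group $H^1_S(\phi(j)\otimes\QQ_p/\ZZ_p)$ is finite if $\phi$ is a Dirichlet character and $j<0$.

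\section{Eisenstein series on symplectic groups}
\label{sec:eis}

\subsection{Siegel modular forms}\label{ss:forms}

We consider holomorphic forms on $\Sp_{2n}$ of vector weight $\bk=(k_1\ge\dots\ge k_n)$ and level prime to $p$. Let $M_\bk(\Gamma,W)\supset S_\bk(\Gamma,W)$ be the modules of forms and of cusp forms with Fourier coefficients in a fixed lattice over $W$. We use two facts.

\begin{enumerate}
\item[(F1)] These modules span the complex spaces, and integrality is preserved by the action of $\Sp_{2n}(\BA_f^p)$. This is the $q$-expansion principle \cite[Ch.~V]{FC}.
\item[(F2)] Suppose that $k_n\ge n+2$, that $\Gamma$ is neat, and that $p$ exceeds a bound depending only on $n$ and $\bk$. Let $Y$ be a finitely generated $W$-module. If an element of $M_\bk(\Gamma,W)\otimes Y$ has vanishing singular Fourier coefficients at all cusps, then it lies in $S_\bk(\Gamma,W)\otimes Y$.
\end{enumerate}
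Fact (F2) holds because the subcanonical extension of the automorphic bundle has no higher cohomology, by Lan and Suh \cite[Thm.~8.13]{LS}. It is essential for us that their bound on $p$ does not involve the level.

\subsection{Siegel Eisenstein series}

Let $n$ be even and $w>n+1$, with $\Psi(-1)=(-1)^w$. The big cell of the Lagrangian Grassmannian consists of the row spaces of the matrices $(1_n,\beta)$ with $\beta$ symmetric. A Schwartz function $\varphi$ on $\Sym_n(\QQ_S)$ defines a section, supported on this cell, of the degenerate principal series of weight $w$ and character $\Psi$. Take the spherical section outside $S$ and the holomorphic one at infinity. Multiply the resulting Eisenstein series by
$$\CN_n=L^S(w,\Psi)\prod_{i=1}^{n/2}L^S(2w-2i,\Psi^2).$$
Up to a factor depending only on $n$ and $w$, the product is \cite[\S\S13, 18]{Sh}
$$E_w(\varphi)=\sum_{T>0}\hat\varphi(T)A_w(T)\,e^{2\pi i\tr Tz},$$
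where
$$A_w(T)=(\det T)^{w-\frac{n+1}2}\,\pi^{\frac n2-w}L^S(w-\tfrac n2,\Psi\chi_D)\prod_{\ell\notin S}b_\ell(T,\Psi(\ell)\ell^{-w}).$$
Here $D$ is the fundamental discriminant attached to $(-1)^{n/2}\det T$. The polynomial $b_\ell(T,X)\in\ZZ[X]$ is the normalized Siegel series, which is zero unless $T$ is integral at $\ell$. It has the following properties \cite{Ki,Kat}. If $\ell^{2e}$ exactly divides $D^{-1}\det T$, then
\begin{equation}\label{eq:fe}
\ell^{e(2w-n-1)}b_\ell(T,x\ell^{-w})=x^{2e}b_\ell(T,x^{-1}\ell^{w-n-1}).
\end{equation}
Since $c$ is even, the form $1_r$ is split at odd primes. If $T\cong1_r\perp T'$ over $\ZZ_\ell$, then
\begin{equation}\label{eq:split}
b_\ell(T,X)=b_\ell(T',\ell^cX).
\end{equation}
By \eqref{eq:fe} at $\ell=p$ and Lemma~\ref{lem:dir}, all $A_w(T)$ lie in $W[\Delta]$.

Now let $n=d+2g$ with $d\in\{0,r\}$. Divide matrices into blocks numbered $0,1,2$, of sizes $d,g,g$. Let $a$ be a positive integer with $4a^2\mid N_0$, and let $N_S$ be the product of $N_0$, the conductor of $\psi$ and the primes in $Q$. Take for $\varphi$ the characteristic function of the set of integral $\beta$ such that
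\begin{equation}\label{eq:supp}
\beta_{01}\equiv\beta_{02}\equiv0\bmod a,\qquad
\begin{pmatrix}\beta_{11}&\beta_{12}\\ \beta_{21}&\beta_{22}\end{pmatrix}\equiv\begin{pmatrix}0&1_g\\1_g&0\end{pmatrix}\bmod N_S.
\end{equation}
Write $E^{(d)}_w$ for the resulting series. It has level $\Gamma(N_S)$ and coefficients in $W[\Delta]$.

\subsection{The pullback formula}

We restrict to $\Sp_{2g}\times\Sp_{2g+2d}$. The first factor, with variable $z_1$, corresponds to block $1$. The second, with variable $z_2$, corresponds to blocks $0$ and $2$. Write $T_1$ and $T_2$ for the two diagonal parts of $T$.

For each partition $\nu$ with at most $g$ parts there is a vector-valued pluriharmonic polynomial $P_\nu^{(d)}(T)$, with rational coefficients depending on $w$ \cite{KV,Ib}. If one multiplies the Fourier coefficients of a form of weight $w$ by it and then restricts, one obtains a holomorphic form of weight $w+\nu$ in $z_1$ and $w+(\nu,0)$ in $z_2$. We call this operator $\CD$. As $\nu$ varies, the components of the $P_\nu^{(d)}$ generate $\QQ[T]$ as a module over $\QQ[T_1,T_2]$.

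Let $F$ be a cusp form of weight $w+\nu$ and level $\Gamma(N_0)$, which is an eigenform at the primes not dividing $N_0$. Put
$$\ell_F(H)=\int_{\Gamma(N_S)\backslash\mathfrak H_g}\langle H,F\rangle,$$
for a measure on $\mathfrak H_g$ that does not depend on the level.

Let $L_0$ be the Lagrangian defined by the matrix $\beta$ with $\beta_{12}=\beta_{21}=1_g$ and all other blocks zero. Its stabilizer projects onto a parabolic subgroup $P$ of $\Sp_{2g+2d}$ with Levi factor $\GL_d\times\Sp_{2g}$. Let $U$ be the unipotent radical of the opposite parabolic. It acts on $\beta$ by translating $\beta_{00}$ and $\beta_{02}$, and by adding multiples of the rows and columns of block $2$ to those of block $0$. Let $U(a)\subset U(\ZZ_\ell)$ be the subgroup in which all these parameters, other than the translation of $\beta_{00}$, are divisible by $a$.

\begin{prop}\label{prop:pull}
\begin{enumerate}
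\item We have
$$\ell_F(\CD E_w^{(0)})=L^S(w-g,F\otimes\Psi)\,F^*,$$
where the $L$-function is the standard one. The map $F\mapsto F^*$ is a conjugate-linear bijection of the space of cusp forms of level $\Gamma(N_0)$. It preserves Hecke eigenvalues and is independent of $S$ and $\Psi$.
\item Up to a factor independent of $S$ and $\Psi$, the form $\ell_F(\CD E_w^{(r)})$ is
$$(\CN_{2g+r}/\CN_{2g})\,L^S(w-g,F\otimes\Psi)$$
times a holomorphic Klingen series induced from $P$. Its section is spherical outside $S$. At $\ell\in S$ it is supported on $P(\QQ_\ell)U(a)$, and its value on $U(a)$ is $F^*$.
\end{enumerate}
\end{prop}

\begin{proof}
This is the formula of Garrett \cite{Ga} and B\"ocherer; see \cite{Sh}. Everything converges absolutely, and we need only identify the local integrals. The Lagrangians \eqref{eq:supp} lie in the open orbit of $\Sp_{2g}\times\Sp_{2g+2d}$, so no other orbit contributes. The Klingen section at $y$ is the integral over $x\in\Sp_{2g}(\BA)$ of the Siegel section at $L_0(x,y)$ against the translate of $\bar F$ by $x$. For $d=0$, in particular, the restricted series is the kernel of a convolution operator.

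Outside $S$, the local integrals multiply to $L^S(w-g,F\otimes\Psi)/\CN_{2g}$.

Let $\ell\in S$. The group $\Sp_{2g}\times U$ acts freely on the orbit of $L_0$. The element $x=\left(\begin{smallmatrix}x_1&x_2\\x_3&x_4\end{smallmatrix}\right)$ takes $L_0$ to the point with
$$\beta_{11}=x_1^{-1}x_2,\qquad\beta_{12}=x_1^{-1},\qquad\beta_{22}=-x_3x_1^{-1}.$$
So \eqref{eq:supp} is the orbit of $L_0$ under the product of $U(a)$ and the principal congruence subgroup of level $N_S$, and the section is $1$ on this group. The local integral is therefore as described, times the volume of the congruence subgroup. This volume cancels against the normalization of $\ell_F$.

At infinity, for $d=0$, the section restricts to a matrix coefficient of the holomorphic discrete series of weight $w+\nu$. It is non-zero because the orbit of $L_0$ is dense. Schur orthogonality now shows that $F\mapsto F^*$ is bijective. It preserves Hecke eigenvalues because unramified representations of $\Sp_{2g}$ have self-dual parameters.
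\end{proof}

\subsection{Choice of the cusp forms}\label{ss:choice}

Let $\bk$ be the weight with $k_i=(g+1-i)(k-1)+i$. Then $\nu=\bk-\kappa$ is a partition, since $m\le k-1$.

By \cite{NT1} and \cite{Ar}, there are cusp forms of degree $g$ and weight $\bk$ with standard $L$-function $L(s,A_g)$. Let $\mathcal F$ be the space of such forms of all levels. Let $\mathcal G$ be the analogous space for the weight $\bk-c$ and the parameter $\bigoplus U_i$. This too is non-zero. Indeed, the global component group embeds in the local one at our chosen inert prime, so Arthur's multiplicity formula can be satisfied by a holomorphic representation.

By a \emph{theta series} we mean one of the weight $c$ forms
$$\theta(z)=\sum_{R\in M_{r\times g}(\QQ)}\Phi(R)\,e^{2\pi i\tr({}^tRRz)},$$
where $\Phi$ is a Schwartz function on $M_{r\times g}(\BA_f)$.

\begin{lemma}\label{lem:theta}
There are $F\in\mathcal F$, $G\in\mathcal G$ and a theta series $\theta$ such that $\theta G$ is not orthogonal to $F$.
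\end{lemma}

\begin{proof}
We first note that every cusp form of weight $c$ is a theta series. Since $r>4g+2$, every local section in degree $2g$ is a Siegel--Weil section for the sum of $r$ squares \cite{KR}. By the Siegel--Weil formula, $E_c^{(0)}$ (with $\Psi=1$ and any level) is therefore a theta series in $z_2$ for each $z_1$. Now apply Proposition~\ref{prop:pull}(a) to an eigenform of weight $c$. Its $L$-value at $c-g=g+2$ is a convergent Euler product, so is non-zero.

Fix non-zero $F$ and $G$, and suppose that the lemma is false. Then $F$ is orthogonal to $h\cdot(G|\gamma)$ for every cusp form $h$ of weight $c$ and every $\gamma\in\Sp_{2g}(\QQ)$. Use the bounded model $\mathbb D$ of $\mathfrak H_g$. A polynomial $\phi$ is integrable in weight $c$, because $c>2g$. Taking its Poincar\'e series for $h$ and unfolding, we find
$$\int_{\mathbb D}\langle\phi\cdot(G|\gamma),F\rangle=0.$$
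Cusp forms have bounded norm, so by continuity this holds for all $\gamma\in\Sp_{2g}(\RR)$. Averaging over the rotations of $\mathbb D$ replaces $G|\gamma$ by its value at $0$, and these values span the coefficient space. So $F$ is orthogonal to all vector-valued polynomials. This is absurd, as its pairing with a homogeneous term of its own Taylor series is the squared norm of that term.
\end{proof}

Choose $a$ so that $\Phi$ is a function on $(2a)^{-1}M_{r\times g}(\ZZ)/aM_{r\times g}(\ZZ)$. By linearity we may take it to be a character of this group. Thus
\begin{equation}\label{eq:Phi}
\Phi(R_1)=e^{4\pi i\tr({}^tR_1R_2)}\quad\text{for some }R_2\in(2a)^{-1}M_{r\times g}(\ZZ).
\end{equation}
We now fix $N_0$. We take it divisible by $4a^2$, by the ramified primes, and by the levels of $F$, $G$ and $\theta$.

The eigenvalues of $\mathcal F$ and $\mathcal G$ are tempered, so they do not occur among non-cuspidal forms of these weights. Each of the two eigenspaces at level $N_0$ therefore has a basis whose Petersson functionals are defined over $\bar\QQ$. Choosing from these bases, we fix $F\in\mathcal F$ and $G\in\mathcal G$ with algebraic functionals such that
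\begin{equation}\label{eq:nonzero}
\int_{\Gamma(N_0)\backslash\mathfrak H_g}\langle\theta G^*,F\rangle\ne0.
\end{equation}
For large $p$ these functionals are integral at level $N_0$. The functionals $\ell_F$ and $\ell_G$ are obtained by composing them with the trace, so by (F1) they are integral for every $S$.

Proposition~\ref{prop:pull}(a) now shows that there is $\Omega\in\CC^\times$ such that $\Omega F^*$ has algebraic coefficients, and that
$$\Theta_Q=L^S(m,A_g\otimes\Psi)/\Omega\in W[\Delta].$$
In the same way, $L^S(m-c,G\otimes\Psi)\,G^*$ is $\Theta_Q^{\ab}$ times a fixed form with algebraic coefficients.

\subsection{The Klingen series and its Fourier coefficients}

Put $\CE=\ell_F(\CD E^{(r)}_\kappa)$. It has degree $g+r$, weight $(\bk,\kappa,\dots,\kappa)$ and coefficients in $W[\Delta]$. For $0\le s\le r$, let $\CE_s$ denote any of the forms of degree $g+s$ obtained by applying Siegel's operator $r-s$ times to $\CE|\gamma$, with $\gamma\in\Sp_{2g+2r}(\ZZ)$. Let $I_s\subset W[\Delta]$ be the ideal generated by the Fourier coefficients of all the forms $\CE_s$. For $s\ge1$, the singular coefficients of $\CE_s$ at every cusp lie in $I_{s-1}$. Put $\Psi_i=\Psi(m-i)$.

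\begin{prop}\label{prop:kl}
\begin{enumerate}
\item $I_0\subset(\Theta_Q)$.
\item Each $\CE_s$ is an eigenform outside $S$, with the eigenvalues of
$$V\oplus\bigoplus_{i=1}^s(\Psi_i\oplus\Psi_i^{-1}).$$
For each $q\in Q$ there is an isotropic subspace of $\FF_q^{2g+2s}$ whose stabilizer in $\Sp_{2g+2s}(\ZZ_q)$ acts on $\CE_s$ by $\chi^{\pm1}$ of the determinant on that subspace.
\item $\Theta_Q^{\ab}\in I_r$.
\end{enumerate}
\end{prop}

\begin{proof}
The archimedean exponent of a constant term of a holomorphic form is determined by its weight. So only the identity Weyl element contributes to the constant terms of our Klingen series, and each $\CE_s$ is the Klingen series of a restriction of the translated section. This gives the eigenvalues in (b). It also gives (a). Indeed, the values of the section on $\Sp_{2g+2r}(\hat\ZZ)$ are zero or unit multiples of translates of $F^*$, and $\CN_{2g+r}/\CN_{2g}$ is a power of $\pi$ times an element of $W[\Delta]$ by Lemma~\ref{lem:dir}. The remaining fixed factor is algebraic because the coefficients of $\CE$ are.

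At $q\in Q$ the section is constant on $U(\ZZ_q)$, with a spherical value. So it transforms as stated under the stabilizer of an isotropic subspace $B$ of dimension $r$. Taking the constant term along the parabolic attached to an isotropic subspace $B'$ replaces $B$ by the image of $B\cap B'^\perp$ in $B'^\perp/B'$. This completes the proof of (b).

For (c), consider the indices
$$T=\begin{pmatrix}1_r&R\\{}^tR&T'+{}^tRR\end{pmatrix},\qquad R=(R_1,R_2),$$
with $R_2$ as in \eqref{eq:Phi}. The coefficient of $E_\kappa^{(r)}$ at $T$ vanishes unless $2aR_1$ is integral. In that case $A_\kappa(T)=A_{\kappa-c}(T')$ by \eqref{eq:split}. By \eqref{eq:supp}, and after changing the sign of $R_2$ if necessary, $\hat\varphi(T)$ is a constant times $\Phi(R_1)\hat\varphi(T')$. Fix $T'_{22}$, and hence $T_2$. Then
\begin{equation}\label{eq:fj}
\sum_T\hat\varphi(T)A_\kappa(T)P_\nu^{(0)}(T')\,e^{2\pi i\tr T_1z_1}
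\end{equation}
is a constant times the product of $\theta(z_1)$ and the $T'_{22}$-th coefficient in $z_2$ of $\CD E^{(0)}_{\kappa-c}$.

Regard $P^{(0)}_\nu(T')$ as a polynomial in $T$. It is equivariant of type $\nu$ for $\GL_g$ acting on block $1$. So we can write it equivariantly over $\QQ$ as
$$B_0(T_2)P_\nu^{(r)}(T)+\sum_jB_j(T_1,T_2)P_{\nu_j}^{(r)}(T),$$
where each $B_j$ with $j\ge1$ is homogeneous of positive degree in $T_1$. The first term contributes to \eqref{eq:fj} the $T_2$-th coefficient of $\CD E_\kappa^{(r)}$, multiplied by $B_0(T_2)$. The others contribute the term of degree zero in $(\mathrm{Im}\,z_1)^{-1}$ of a sum of Maass--Shimura derivatives of total weight $\bk$.

A nearly holomorphic form of given weight is determined by that term. To see this, treat $\bar z_1$ as an independent variable on the compact dual. The term in question is the value at the point at infinity, whose orbit under a congruence subgroup is Zariski dense. Since \eqref{eq:fj} and the first contribution are holomorphic modular forms, their difference is equal to the sum of derivatives. It is therefore killed by $\ell_F$. We conclude that all Fourier coefficients of
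$$H(z_2)=\ell_F\bigl(\theta(z_1)\,\CD E^{(0)}_{\kappa-c}(z_1,z_2)\bigr)$$
lie in $I_r$.

The form $H$ has level $\Gamma(N_0)$. Indeed $F$ and $\theta$ do, and the convolution operator in the proof of Proposition~\ref{prop:pull} commutes with $\Sp_{2g}(\ZZ_\ell)$. So the integral of $\langle H,G\rangle$ over $\Gamma(N_0)\backslash\mathfrak H_g$ lies in $I_r$. Exchange the order of integration and apply Proposition~\ref{prop:pull}(a) to $G$. The integral becomes
$$L^S(m-c,G\otimes\Psi)\int_{\Gamma(N_0)\backslash\mathfrak H_g}\langle\theta G^*,F\rangle,$$
which by \eqref{eq:nonzero} is a constant times $\Theta_Q^{\ab}$.
\end{proof}

\section{Congruences with cusp forms}
\label{sec:cong}

\subsection{Galois representations of cusp forms}

Let $1\le s\le r$ and $n=g+s$. Let $\Pi$ be a cuspidal representation of $\Sp_{2n}(\BA)$ which is unramified outside $S$ and holomorphic of weight $(\bk,\kappa,\dots,\kappa)$. By \cite{Ar}, \cite{CH} and \cite{Ca}, its standard parameter gives rise to a semisimple representation $\rho_\Pi$ of $G_\QQ$ of dimension $2n+1$. This is compatible with the local Arthur parameters away from $p$. At $p$ it is crystalline, with weights of absolute value at most $g(k-1)$.

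\begin{lemma}\label{lem:cusp}
\begin{enumerate}
\item For $1\le b\le s$, no subrepresentation of $\rho_\Pi$ has residual semisimplification $\bar\Psi_1\oplus\dots\oplus\bar\Psi_b$.
\item Let $q\in Q$. Suppose that the stabilizer of a non-zero isotropic subspace of $\FF_q^{2n}$ acts on a non-zero vector of $\Pi_q$ by $\delta\circ\det$, where $\delta$ is a character of $\Delta_q$. Then inertia at $q$ acts on $\rho_\Pi$ through its maximal pro-$p$ quotient, and
$$(\tau_q-\delta(\tau_q))(\tau_q-\delta(\tau_q)^{-1})(\tau_q-1)^{2n+1}=0.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The determinant of such a subrepresentation is crystalline. Since $p$ is large, it is a finite order twist of the cyclotomic character raised to the power $\sum_{i\le b}(m-i)$. On the other hand, $\Pi_\ell$ is unitary. So a product of $b$ of its Satake parameters has absolute value at most $\ell^{\sum_{i\le b}(n+1-i)}$, and the same holds for the inverse of the product. This contradicts $m>n+1$.

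(b) The Jacquet module of $\Pi_q$ along the corresponding parabolic has a subquotient $\sigma\tilde\delta\otimes\sigma'$. Here $\sigma$ and $\sigma'$ are unramified, and $\tilde\delta$ extends $\delta$. The members of an Arthur packet have the extended cuspidal support prescribed by its parameter \cite{Mo}. So the eigenvalues of inertia on $\rho_\Pi$ are $1$, $\delta$ and $\delta^{-1}$. This suffices if $\delta=1$.

Otherwise $\delta^2\ne1$. Induction is then an equivalence on this Bernstein block, and $\Pi_q$ is the full induced representation of $\sigma\tilde\delta\otimes\sigma'$. The local Arthur parameter has the form $\phi\oplus\phi'\oplus\phi^\vee$, where $\phi$ is its $\delta$-isotypic part. Its packet consists of constituents of representations induced from the Levi subgroup, and their $\GL$-component is the representation attached to $\phi$ \cite[\S2.4]{Ar}. That component must be $\sigma\tilde\delta$. As $\sigma$ is unramified, $\phi$ has no monodromy. So $\tau_q$ is semisimple on the $\delta^{\pm1}$-parts of $\rho_\Pi$.
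\end{proof}

\subsection{A divisibility}

Consider the two ideals
$$\mathfrak b=\prod_{i=1}^r\fa_Q(V_i)\prod_j\fa_Q(D_j),\qquad
\mathfrak c=p\,\Bigl(\prod_{q\in Q}X_q\Bigr)\,\fa_Q(V_1)\prod_j\fa_Q(D_j).$$
The first will control powers of $p$. The second involves only one twist of $V$, and will control everything else.

\begin{theorem}\label{thm:div}
There is a bounded integer $e$ such that $\Theta_Q$ divides $x^e\Theta_Q^{\ab}$ in $W[\Delta]$, for every $x\in\mathfrak b$ and every $x\in\mathfrak c$.
\end{theorem}

\begin{proof}
By parts (a) and (c) of Proposition~\ref{prop:kl}, it suffices to show that a bounded power of $x$ carries $I_s$ into $I_{s-1}$ for $1\le s\le r$. Fix one of the forms $\CE_s$, and let $J\subset W[\Delta]$ be the annihilator of its reduction modulo $I_{s-1}$. We must show that $J$ contains a bounded power of $x$. We may assume that $J$ is proper. During the proof we replace $W$ by a sufficiently large subring which is finite over $\CO$.

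Let $\Gamma$ be the level which is principal at $S_1$ and which at $q\in Q$ is the kernel of the character in Proposition~\ref{prop:kl}(b). By (F2), the reduction of $\CE_s$ lies in $S(\Gamma,W)\otimes W[\Delta]/I_{s-1}$. Consider the $W[\Delta]$-algebra of endomorphisms of $S(\Gamma,W)\otimes W[\Delta]$ generated by the Hecke operators outside $S\cup\{p\}$ and the diamond operators at $Q$. Its action on $\CE_s$ defines a surjection onto $W[\Delta]/J$. Let $\TT$ be the corresponding local factor, and $\fk$ the kernel of $\TT\to W[\Delta]/J$. The ring $\TT$ is reduced, and finite and flat over $W$.

Let $\CR$ be the image of $\TT[G_\QQ]$ in $\prod\End(\rho_\Pi)$, the product being over the points of $\TT[1/p]$. Its trace takes values in $\TT$. Modulo $\fk$ it is the sum of the traces of the $2s+1$ representations $V$ and $\Psi_i^{\pm1}$, which we call $\rho_u$. Their reductions are absolutely irreducible and distinct.

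By \cite[\S\S1.4--1.5]{BC}, $\CR$ is a generalized matrix algebra, with $\TT$-modules $\CA_{uv}$ satisfying $\CA_{uv}\CA_{vu}\subset\fk$ for $u\ne v$. Put
$$\bar\CA_{uv}=\CA_{uv}\Big/\Bigl(\fk\CA_{uv}+\sum_{y\ne u,v}\CA_{uy}\CA_{yv}\Bigr).$$
For a finite $W[\Delta]/J$-module $Y$, the construction of \cite[Thm.~1.5.5]{BC} embeds $\Hom(\bar\CA_{uv},Y)$ in the group of extensions of $\rho_v$ by $\rho_u\otimes Y$. These extensions are $\CR$-modules. Hence they are unramified outside $S\cup\{p\}$ and finite at $p$, and they satisfy the relation of Lemma~\ref{lem:cusp}(b). In particular each $\bar\CA_{uv}$ has a bounded number of generators. The same is then true of $\CA_{uv}$. Indeed, by Nakayama's lemma it is generated by products of lifts of such generators along paths without repeated indices.

Let $B$ be the set of indices of $\Psi_1,\dots,\Psi_s$ if $x\in\mathfrak b$, and that of $\Psi_1$ alone if $x\in\mathfrak c$. We claim that a bounded power $x'$ of $x$ kills $\bar\CA_{uv}$ whenever $v\in B$ and $u\notin B$. Let $\rho_v=\Psi_i$. By Lemma~\ref{lem:sel}(a), the module is killed by $\fa_Q(V_i)$ if $\rho_u=V$, and by $\fa_Q(D_{i+j})$ if $\rho_u=\Psi_j^{-1}$.

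There remains the case where $x\in\mathfrak c$, $\rho_v=\Psi_1$ and $\rho_u=\Psi_j$ with $j\ge2$. Here we obtain classes in $H^1_S(Y(1-j))$, with trivial action on $Y$. On the extension, $\tau_q$ acts as $\chi(\tau_q)+\mathsf n$, where $\mathsf n$ has square zero. The relation of Lemma~\ref{lem:cusp}(b) gives
$$(\chi(\tau_q)-\chi(\tau_q)^{-1})\,X_q^{2n+1}\,\mathsf n=0.$$
(If the isotropic subspace is zero, then all the $\rho_\Pi$ are unramified at $q$ and $\mathsf n=0$.) So multiplication by $\prod X_q^{2n+2}$ carries our classes into $H^1_{S_1}(Y(1-j))$. By Soul\'e's theorem and the argument of Lemma~\ref{lem:sel}(a), this group is killed by a power of $p$ independent of $Q$ and $Y$. The claim follows.

Let $\CA=\bigoplus\CA_{uv}$, the sum being over $v\in B$ and $u\notin B$. Let $\CA^{(t)}$ be the submodule generated by the products $\CA_{uy_1}\CA_{y_1y_2}\cdots\CA_{y_{t-1}v}$ with consecutive indices distinct. Each such product has a factor to which the claim applies, so
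$$x'\CA^{(t)}\subset\CA^{(t+1)}+\fk\CA.$$
When $t=2s+1$ some index is repeated, so $\CA^{(t)}\subset\fk\CA$. Hence $x'^{2s}\CA\subset\fk\CA$.

Finally, $\CA$ is a faithful $\TT$-module. If it vanished at a point $\Pi$, the idempotent belonging to $B$ would cut out a subrepresentation of $\rho_\Pi$, contrary to Lemma~\ref{lem:cusp}(a). As $\CA$ has a bounded number of generators, the determinant trick shows that a bounded power of $x'$ lies in $\fk$, and so in $J$.
\end{proof}

\section{The patching construction}
\label{sec:patch}

In this section we assume:
\begin{enumerate}
\item[(H)] $\psi$ is non-trivial and of order prime to $p$, and $H^2(\QQ_\ell,\bar L)=0$ for all $\ell\in S_1$ and $L\in\CL$.
\end{enumerate}

\subsection{Auxiliary primes}

We use three elements of $G_\QQ$, all acting trivially on $\mu_{p^\infty}$. The last two depend on a number $\alpha\in1+p\ZZ_p$, which will be chosen later.

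\begin{itemize}
\item Let $\sigma_0$ be an element of inertia, at a prime dividing the conductor of $\psi$, with $\psi(\sigma_0)\ne1$. It acts trivially on $V$ and on the $U_i$.
\item Let $\sigma_1\in G_{K^{\ab}}$ satisfy $\rho_f(\sigma_1)=\left(\begin{smallmatrix}\alpha&1\\0&\alpha^{-1}\end{smallmatrix}\right)$.
\item Let $\sigma_2=\sigma_1\iota$, where $\iota$ is an element of inertia at $\ell_0$ with $\eta(\iota)=-1$.
\end{itemize}
For each $L\in\CL$, one of these elements, which we call $\sigma_L$, has one-dimensional coinvariants on $\bar L$. We take $\sigma_L=\sigma_1$ for $V_i$ and $C_0$, and $\sigma_L=\sigma_2$ for $C_i$ with $i\ge1$. For $D_j$ we take $\sigma_0$ if $\psi^2(\sigma_0)=1$, and $\sigma_1$ otherwise.

Let $\CK_n$ be the field cut out modulo $p^n$ by $\rho_f$, the $U_i$, $\psi$ and the cyclotomic character. An \emph{auxiliary prime of type $\sigma$} is a sequence $q=(q_n)$ of primes outside $S_1\cup\{p\}$ such that $q_n$ has a Frobenius element $\phi_q$ agreeing with $\sigma$ on $\CK_n$. Then $q_n\equiv1\bmod p^n$, and we take $\Delta_{q_n}$ of order $p^n$.

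Fix an auxiliary prime $q_0$ of type $\sigma_0$. A finite set $Q\ni q_0$ of auxiliary primes is \emph{admissible} if, for each $n$, the primes are distinct and the $\phi_q$ can be chosen so that
$$\chi(\phi_{q_0})=1,\qquad\chi(\phi_q)=\chi(\tau_{q_0})\quad(q\ne q_0).$$
Subsets of $Q$ containing $q_0$ are again admissible.

\begin{lemma}\label{lem:cheb}
Let $Q$ be admissible and $\sigma\in\{\sigma_0,\sigma_1,\sigma_2\}$. There are finite Galois extensions $\CK'_n\supset\CK_n$ of $\QQ$, and lifts $\sigma'_n\in\Gal(\CK'_n/\QQ)$ of $\sigma|_{\CK_n}$, with the following properties.
\begin{enumerate}
\item If $q$ is a sequence of new primes with Frobenius elements $\sigma'_n$, then $Q\cup\{q\}$ is admissible.
\item $H^1(\Gal(\CK_n'/\QQ),B)=0$ for $B=\bar L$ or $\bar L^*(1)$, with $L\in\CL$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $q\in Q$, adjoin to $\CK_n$ the abelian field with group $\Delta_{q_n}$ and a $p^n$-th root of $q_n$. Then $\Gal(\CK'_n/\CK_n)$ is a $G_\QQ$-stable subgroup of
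$$\bigoplus_{q\in Q}\bigl(\ZZ/p^n\oplus\ZZ/p^n(1)\bigr).$$
The element $\tau_q$ lies in the $q$-th summand and generates both its coordinates. Since $\omega\ne1$, the subgroup is everything. The conditions on a new prime are that it split in the Kummer extensions and have a prescribed image in the $\Delta_{q_n}$. They can therefore be imposed together with its type. This gives (a).

The group $\Gal(\CK'_n/\QQ)$ is an extension of its residual image $\Gamma_0$ by a $p$-group. By Dickson's theorem, $\Gamma_0$ has a normal subgroup $\SL_2(\FF')$ of index prime to $p$. This acts on $B$ trivially or by $\Sym^{2g}$, so $H^1(\Gamma_0,B)=0$ for $p>2g+3$. Over $\bar\FF$, the chief factors of the $p$-group have constituents among $1$, $\eta$, $\omega$ and the conjugates of $\mathrm{ad}^0\bar\rho_f$. None of these is isomorphic to $B$, by Lemma~\ref{lem:list}(b). So (b) follows from inflation and restriction.
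\end{proof}

Fix a non-principal ultrafilter on the set of indices $n$. Let $W'$ be the inverse limit over $b$ of the ultrapowers of $W/\varpi^b$. It is a complete discrete valuation ring with uniformizer $\varpi$. For admissible or empty $Q$, put
$$\Lambda_Q=W'[[X_q:q\in Q]],\qquad t=X_{q_0}.$$
This ring is a unique factorization domain. Every quotient of $W[[X_q]]$ by a power of its maximal ideal is a quotient of the $n$-th group ring $W[\Delta]$ for large $n$. So any sequence of elements of these group rings has a limit in $\Lambda_Q$, and taking limits is a ring homomorphism.

From now on $\Theta_Q$, $\Theta_{i,Q}$ and $\Theta_Q^{\ab}$ denote the limits of the elements defined earlier, and $\fa_Q(L)$ is the ideal generated by limits of elements of the Fitting ideals. Let $\CS_Q$ generate $\fa_Q(V_1)$, and put
$$\fd_Q=\Theta_Q^{\ab}\prod_j\fa_Q(D_j).$$
As the exponent in Theorem~\ref{thm:div} is bounded, every prime element $h$ dividing $\Theta_Q$ satisfies
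\begin{equation}\label{eq:rad}
\fd_Q\prod_i\fa_Q(V_i)\subset(h)\qquad\text{and}\qquad p\,\Bigl(\prod_{q\in Q}X_q\Bigr)\,\CS_Q\,\fd_Q\subset(h).
\end{equation}

Setting $X_q=0$ for a prime $q\ne q_0$ takes the objects attached to $Q$ to those attached to $Q\setminus\{q\}$, multiplied by the limit of an Euler factor. For the ideals $\fa_Q(L)$ this is an inclusion, as in Lemma~\ref{lem:sel}(b). If $q$ has type $\sigma$, the limit of $P_q(L)$ is $\det(1-(1+t)^{e_L}\sigma\mid L^*)$. We record three consequences.
\begin{enumerate}
\item[(E1)] None of these factors is divisible by $\varpi$.
\item[(E2)] For $\Theta_{i,Q}$ and $\fa_Q(D_j)$, the factor is a unit times a power of $t$.
\item[(E3)] For $\Theta_Q$ and $\CS_Q$, the factor is a unit if $q$ has type $\sigma_0$. Otherwise it is $\prod_{j=-g}^g(1-(1+t)\alpha^{2j})$, up to a unit.
\end{enumerate}
In passing from $\{q_0\}$ to the empty set, all the factors are units, except for those of the $D_j$ when $\psi^2(\sigma_0)=1$. In particular $\Theta_Q\ne0$ for every admissible $Q$.

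\subsection{Annihilating the Selmer groups}

\begin{prop}\label{prop:kill}
Let $Q$ be admissible, $q_0\in Q'\subset Q$ and $L\in\CL$. There is a set $Q''$ of auxiliary primes of type $\sigma_L$ such that $Q\cup Q''$ is admissible and the following holds for $Q_L=Q'\cup Q''$. Let $R$ be the quotient of $\Lambda_{Q_L}$ by
\begin{itemize}
\item $\varpi$ and the $X_q$ with $q$ of type $\sigma_0$, if $L=V_i$;
\item $t$, if $L=C_i$;
\item all the $X_q-t$, if $L=D_j$.
\end{itemize}
Then the image of $\fa_{Q_L}(L)$ in $R$ contains $\prod_{q\in Q_L}X_q^{d_q}$, where $d_q=\dim\bar L/(\phi_q-1)\bar L$.
\end{prop}

\begin{proof}
Put $\phi'_q=\phi_q\tau_q^{-1}$ if $L=D_j$ and $q\ne q_0$, and $\phi'_q=\phi_q$ otherwise. Then $\chi(\phi'_q)=1$ in $R$. For each $n$, let $H(Q')$ be the group of classes in $H^1_{S_1\cup Q'}(\bar L)$ which vanish on the subgroup generated by $\phi'_q$ for every $q\in Q'$. Let $H^*(Q')$ be the dual Selmer group.

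The local condition at $q\in Q'$ has dimension $d_q=\dim H^0(\QQ_q,\bar L)$. By (H), the primes of $S_1$ contribute nothing to the Greenberg--Wiles formula. So Lemma~\ref{lem:list}(c) gives $\dim H(Q')\le\dim H^*(Q')$.

Suppose that $x\in H(Q')$ is non-zero, and choose a non-zero $y\in H^*(Q')$. By Lemma~\ref{lem:cheb}(b), these classes restrict to non-zero homomorphisms on $G_{\CK'_n}$. Their images span $\bar L$ and $\bar L^*(1)$, by irreducibility. Among the lifts $\phi$ of $\sigma'_n$, the proportion for which $x(\phi)$ vanishes in the coinvariants is thus at most $1/p$, and likewise for $y$. By Chebotarev's theorem there is a new prime $q$ at which both classes have non-zero localization.

The unramified and singular parts of $H^1(\QQ_q,\bar L)$ are one-dimensional. Global reciprocity, applied with $y$, shows that every class in $H(Q'\cup\{q\})$ is unramified at $q$. So this group is a subgroup of $H(Q')$ not containing $x$. The dimension of $H(Q')$ is bounded independently of $n$. After finitely many steps we therefore have $H(Q_L)=0$ for all $n$ in a set belonging to the ultrafilter.

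Let $R_0$ be a finite quotient of the ring defined like $R$ with $\CO$ in place of $W'$, and take $n$ large in this set. On $B=L\otimes R_0^\vee$, the element $\tau_q-1$ acts as a unit times $X_q$, and
$$B/(\phi'_q-1)B\cong(R_0^\vee)^{d_q}.$$
The elements $\phi'_q$ and $\tau_q$ commute on the extension defined by a cocycle $z$, so
$$(\tau_q-1)z(\phi'_q)=(\phi'_q-1)z(\tau_q).$$
Evaluation at the $\phi'_q$ therefore defines a map
$$H^1_{S_1\cup Q_L}(B)\to\bigoplus_{q\in Q_L}R_0^\vee[X_q]^{d_q}.$$
The socle of its kernel is $H(Q_L)=0$, so it is injective. Hence $\CX_{Q_L}(L)\otimes R_0$ is a quotient of $\bigoplus(R_0/X_q)^{d_q}$, and its Fitting ideal contains $\prod X_q^{d_q}$. This holds for every $R_0$, and ideals of $R$ are closed.
\end{proof}

\begin{coro}\label{coro:cm}
If $L=C_i$ and $Q'=\{q_0\}$, then $\Theta_{i,Q_L}$ is congruent modulo $t$ to a unit times $\prod_{q\in Q''}X_q$.
\end{coro}

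\begin{proof}
The Euler factor at each $q\in Q''$ vanishes modulo $t$. So the reduction of $\Theta_{i,Q_L}$ is divisible by each $X_q$, and hence by their product. Now set $X_q=\zeta_p-1$ for all $q\in Q''$. This corresponds to a character of $\Delta$ for each $n$. By Propositions~\ref{prop:cm} and~\ref{prop:kill}, the value of $\Theta_{i,Q_L}$ there divides that of the product. The quotient is therefore a unit.
\end{proof}

\subsection{A class number formula}

\begin{theorem}\label{thm:selmer}
Suppose that $p$ is large and that (H) holds. Then $H^1_{S_1}(V_1\otimes\QQ_p/\ZZ_p)$ is finite, and the Fitting ideal of its dual is generated over $W$ by $L^{S_1}(m,A_g\otimes\psi)/\Omega$.
\end{theorem}

\begin{proof}
We must show that $\Theta_\emptyset$ and $\CS_\emptyset$ differ by a unit.

\smallskip\noindent
\emph{Step 1: the choice of $\alpha$.} We first find an admissible set $Q_0$, consisting of primes of type $\sigma_0$, with $\fd_{Q_0}\ne0$. If $\psi^2(\sigma_0)\ne1$, then $Q_0=\{q_0\}$ will do, by Soul\'e's theorem. Otherwise apply Proposition~\ref{prop:kill} with $Q'=\{q_0\}$ to each $D_j$ in turn, and use (E2). Choose a non-zero $x_0\in\fd_{Q_0}$. As $\alpha$ varies, the elements
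$$\epsilon=1-(1+t)\alpha^2$$
are pairwise non-associate primes of $\Lambda_{Q_0}$. Choose $\alpha$ so that $\epsilon$ does not divide $t\,x_0\,\Theta_{Q_0}$.

\smallskip\noindent
\emph{Step 2: the choice of $Q$.} Enlarge $Q_0$ by applying Proposition~\ref{prop:kill}, with $Q'=\{q_0\}$, to each $L\in\CL$ not yet treated. Then apply it once more to $L=V_1$, taking for $Q'$ the whole set obtained so far. Call the result $Q$. It contains a subset $Q_L$ for each $L$, and the primes in $Q_1=Q\setminus Q_0$ have type $\sigma_1$ or $\sigma_2$.

By Proposition~\ref{prop:kill}, Corollary~\ref{coro:cm} and (E1), none of the $\fa_Q(L)$ and $\Theta_{i,Q}$ is divisible by $\varpi$. The first inclusion in \eqref{eq:rad} shows that $\varpi\nmid\Theta_Q$.

\smallskip\noindent
\emph{Step 3: $\CS_Q$ divides $\Theta_Q$.} Let $\fn$ be the ideal generated by $\varpi$ and the $X_q$ with $q\in Q_0$. By the last application of Proposition~\ref{prop:kill}, $\CS_Q$ divides $\prod_{q\in Q_1}X_q$ modulo $\fn$. So each prime factor $h$ of $\CS_Q$ is congruent modulo $\fn$ to a unit times $\prod_{q\in Q(h)}X_q$, for a non-empty set $Q(h)\subset Q_1$. Moreover $\CS_Q$ is square-free, and the sets $Q(h)$ are disjoint.

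Fix such a factor $h$ and a prime $q\in Q(h)$. Consider the prime ideal $\fp=(X_q,\epsilon)$. By (E3) it contains $\Theta_Q$, and hence a prime factor $h'$ of $\Theta_Q$. By (E2) there is $x\in\fd_Q$ whose image in $\Lambda_{Q_0}$ is $x_0$ times a power of $t$. The choice of $\alpha$ ensures that $\fp$ contains none of $x$, $p$, or the $X_{q'}$ with $q'\ne q$. Also $h'$ is not associate to $X_q$, because $\Theta_Q$ is non-zero modulo $X_q$.

The second inclusion in \eqref{eq:rad} now forces $h'$ to divide $\CS_Q$. Since $\epsilon\in\fn$, the reduction of $h'$ modulo $\fn$ is divisible by $X_q$. So $q\in Q(h')$, and $h'$ is associate to $h$. Thus every prime factor $h$ of $\CS_Q$ divides $\Theta_Q$ and lies in one of the ideals $\fp$. Write $\Theta_Q=u\,\CS_Q$.

By (E3), the image of $u$ in $\Lambda_{Q_0}$ divides $\Theta_{Q_0}$, so it is prime to $\epsilon$. Hence $u$ lies in none of the ideals $\fp$, and is prime to $\CS_Q$. Specializing further, we find that $\Theta_\emptyset$ is a unit times $u(0)\,\CS_\emptyset$. In particular $u(0)\ne0$ and $\CS_\emptyset\ne0$.

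\smallskip\noindent
\emph{Step 4: $u$ is a unit.} Suppose that $h$ is a prime factor of $u$. Then $h(0)\ne0$, so $h$ divides no $X_q$. It divides neither $p$ nor $\CS_Q$, by Steps 2 and 3. By \eqref{eq:rad}, it divides some $\Theta_{i,Q}$, or every element of some $\fa_Q(D_j)$. Put $L=C_i$ or $D_j$ accordingly.

The image of $h$ in $\Lambda_{Q_L}$ has non-zero constant term, so it is prime to $t$. By (E2) it divides $\Theta_{i,Q_L}$, or every element of $\fa_{Q_L}(D_j)$. By Corollary~\ref{coro:cm} or Proposition~\ref{prop:kill}, the image of $h$ in the power series ring $R$ over $W'$ then divides a monomial. A divisor of a monomial with non-zero constant term is a unit. So $h$ is a unit, which is a contradiction.
\end{proof}

\section{The Bloch--Kato conjecture for $M$ and $M^D$}
\label{sec:bk}

Let $\Sigma$ be the set of primes which are not large. For each $\ell\mid N_0$, consider the eigenvalues of a lift of $\Frob_\ell$ on
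$$V(m-i+1),\qquad U_i(m-c),\qquad\CO(2m-j+1),$$
with $i$ and $j$ in the ranges used to define $\CL$. They are algebraic numbers independent of $\lambda$. Their absolute values are less than $1$, since those on $V$ are at most $\ell^g$ and $m-r>g$. Let $Z$ consist of their inverses and the square roots of their inverses. No element of $Z$ is a root of unity.

\begin{theorem}\label{thm:bk}
With these sets $\Sigma$ and $Z$, let $\psi$ and $\lambda$ satisfy the hypotheses of Theorem~\ref{thm:main}. Then $H^1_f(\QQ,M_\lambda)=H^1_f(\QQ,M^D_\lambda)=0$, and the $\lambda$-part of the Bloch--Kato conjecture holds for $M$ and $M^D$.
\end{theorem}

\begin{proof}
We first check (H). By local duality, we need $\bar L^*(1)$ to have no invariants at the primes of $S_1$. At $\ell\mid N_0$ this follows from hypothesis (a). At a prime dividing the conductor of $\psi$, inertia acts by the reduction of $\psi^{e_L}$. This is non-trivial unless $L=D_j$ and $\psi^2$ is unramified, and that case is covered by hypothesis (b).

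So Theorem~\ref{thm:selmer} applies, and $H^1_f(\QQ,M_\lambda^D)=0$. Since $M$ is critical and $M_\lambda$ is irreducible, also $H^1_f(\QQ,M_\lambda)=0$ by \cite[II.2.2.2]{FP}.

Next we compare $\Omega$ with Deligne's period. For large $p$, fixed rational bases of the realizations of $A_g$ span the Betti lattice corresponding to $V$ and its Fontaine--Laffaille lattice \cite[\S\S1, 5]{DFG}. With respect to such bases, the period of $M$ is
$$(2\pi i)^{(g+1)m}\,c^\pm(A_g)\cdot(\text{a power of the Gauss sum of }\psi),$$
up to a unit, where $\pm=(-1)^g$; see \cite{De}. The Gauss sum is a unit at $p$. The critical values $\pi^{-(g+1)m}L^S(m,F\otimes\psi)$ are algebraic multiples of one number, independent of $m$ and $\psi$ \cite{Li}. By Chen's proof of Deligne's conjecture for symmetric powers \cite[Thm.~A]{Ch}, that number can be taken to be $c^\pm(A_g)$. Hence
$$\Omega\big/\bigl((2\pi i)^{(g+1)m}c^\pm(A_g)\bigr)$$
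is algebraic. It is independent of $p$ and $\psi$, so it is one of our constants.

The Tamagawa factor at $p$ is trivial for the Fontaine--Laffaille lattice \cite[Thm.~4.1]{BK}, and the global $H^0$ terms vanish by irreducibility. By the imprimitive form of the conjecture in \cite[\S8.3]{DFG}, the $\lambda$-part of the conjecture for $M$ is now exactly Theorem~\ref{thm:selmer}.

We pass to $M^D$ as at the end of \cite[\S8.3]{DFG}. The two Tate--Shafarevich groups have the same length, and the Tamagawa factors away from $p$ agree. Those at $p$ are both trivial. By the functional equation and \cite[\S5]{De}, the two normalized $L$-values differ by the product of a constant, powers of Gauss sums, and an $\epsilon$-factor. The last is a unit away from the conductor \cite[\S8.2]{DFG}. So the conjecture for $M^D$ follows from that for $M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:main}]
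Since $d$ is odd, $\psi$ is even and hypothesis (b) is empty. Let $\Sigma_d$ consist of $\Sigma$, the primes dividing $d$, and the primes below the divisors of the finitely many non-zero numbers $\zeta-z$ with $\zeta^d=1$ and $z\in Z$. Then hypothesis (a) holds for all $p\notin\Sigma_d$.
\end{proof}

\begin{thebibliography}{CLW}

\bibitem[Ar]{Ar} J.~Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloq. Publ. 61, 2013.

\bibitem[AGI]{AGI} H.~Atobe, W.~T.~Gan, A.~Ichino, T.~Kaletha, A.~M\'inguez and S.~W.~Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, preprint, 2024.

\bibitem[BC]{BC} J.~Bella\"iche and G.~Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).

\bibitem[BK]{BK} S.~Bloch and K.~Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser, 1990.

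\bibitem[BF]{BF} A.~Burungale and M.~Flach, \emph{The conjecture of Birch and Swinnerton-Dyer for certain elliptic curves with complex multiplication}, arXiv:2206.09874.

\bibitem[Ca]{Ca} A.~Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).

\bibitem[CLW]{CLW} F.~Castella, Z.~Liu and X.~Wan, \emph{Kato's main conjecture for nonordinary modular forms}, arXiv:2608.29470.

\bibitem[Ch]{Ch} S.-Y.~Chen, \emph{Algebraicity of ratios of Rankin--Selberg $L$-functions and applications to Deligne's conjecture}, arXiv:2205.15382.

\bibitem[CH]{CH} G.~Chenevier and M.~Harris, \emph{Construction of automorphic Galois representations, II}, Camb. J. Math. 1 (2013).

\bibitem[De]{De} P.~Deligne, \emph{Valeurs de fonctions $L$ et p\'eriodes d'int\'egrales}, Proc. Sympos. Pure Math. 33, part 2, 1979.

\bibitem[DFG]{DFG} F.~Diamond, M.~Flach and L.~Guo, \emph{Adjoint motives of modular forms and the Tamagawa number conjecture}, arXiv, December 2025; shorter version in Ann. Sci. \'Ecole Norm. Sup. 37 (2004), 663--727. Section numbers refer to the longer version.

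\bibitem[Du]{Du} N.~Dummigan, \emph{Symmetric square $L$-functions and Shafarevich--Tate groups}, Experiment. Math. 10 (2001).

\bibitem[DW]{DW} N.~Dummigan and M.~Watkins, \emph{Critical values of symmetric power $L$-functions}, Pure Appl. Math. Q. 5 (2009).

\bibitem[FC]{FC} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[FP]{FP} J.-M.~Fontaine and B.~Perrin-Riou, \emph{Autour des conjectures de Bloch et Kato}, Proc. Sympos. Pure Math. 55, part 1, 1994.

\bibitem[Ga]{Ga} P.~Garrett, \emph{Pullbacks of Eisenstein series; applications}, Automorphic forms of several variables, Birkh\"auser, 1984.

\bibitem[Gu]{Gu} L.~Guo, \emph{On the Bloch--Kato conjecture for Hecke $L$-functions}, J. Number Theory 57 (1996).

\bibitem[HD]{HD} C.~Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

\bibitem[Han]{Han} B.~Han, \emph{On Bloch--Kato's Tamagawa number conjecture for Hecke characters of imaginary quadratic number fields}, arXiv:math/9707236.

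\bibitem[HT]{HT} H.~Hida and J.~Tilouine, \emph{Symmetric power congruence ideals and Selmer groups}, J. Inst. Math. Jussieu 19 (2020).

\bibitem[HK]{HK} A.~Huber and G.~Kings, \emph{Bloch--Kato conjecture and main conjecture of Iwasawa theory for Dirichlet characters}, Duke Math. J. 119 (2003).

\bibitem[Ib]{Ib} T.~Ibukiyama, \emph{On differential operators on automorphic forms and invariant pluri-harmonic polynomials}, Comment. Math. Univ. St. Pauli 48 (1999).

\bibitem[JK]{JK} J.~Johnson-Leung and G.~Kings, \emph{On the equivariant main conjecture for imaginary quadratic fields}, J. Reine Angew. Math. 653 (2011); arXiv:0804.2828.

\bibitem[KV]{KV} M.~Kashiwara and M.~Vergne, \emph{On the Segal--Shale--Weil representations and harmonic polynomials}, Invent. Math. 44 (1978).

\bibitem[Ka]{Ka} K.~Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).

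\bibitem[Kat]{Kat} H.~Katsurada, \emph{An explicit formula for Siegel series}, Amer. J. Math. 121 (1999).

\bibitem[KM]{KM} H.~Katsurada and S.~Mizumoto, \emph{Congruences for Hecke eigenvalues of Siegel modular forms}, Abh. Math. Semin. Univ. Hambg. 82 (2012).

\bibitem[Ki]{Ki} Y.~Kitaoka, \emph{Dirichlet series in the theory of Siegel modular forms}, Nagoya Math. J. 95 (1984).

\bibitem[KR]{KR} S.~Kudla and S.~Rallis, \emph{Ramified degenerate principal series representations for $\Sp(n)$}, Israel J. Math. 78 (1992).

\bibitem[Ku]{Ku} M.~Kurihara, \emph{The structure of Selmer groups of elliptic curves and modular symbols}, arXiv:1407.2465.

\bibitem[LS]{LS} K.-W.~Lan and J.~Suh, \emph{Vanishing theorems for torsion automorphic sheaves on general PEL-type Shimura varieties}, Adv. Math. 242 (2013).

\bibitem[Li]{Li} Z.~Liu, \emph{$p$-adic $L$-functions for ordinary families on symplectic groups}, J. Inst. Math. Jussieu 19 (2020); \emph{The doubling archimedean zeta integrals for $p$-adic interpolation}, Math. Res. Lett. 28 (2021).

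\bibitem[LZ1]{LZ1} D.~Loeffler and S.~L.~Zerbes, \emph{Iwasawa theory for the symmetric square of a modular form}, J. Reine Angew. Math. 752 (2019).

\bibitem[LZ2]{LZ2} D.~Loeffler and S.~L.~Zerbes, \emph{On the Bloch--Kato conjecture for the symmetric cube}, J. Eur. Math. Soc. 25 (2023).

\bibitem[MR]{MR} B.~Mazur and K.~Rubin, \emph{Kolyvagin systems}, Mem. Amer. Math. Soc. 168 (2004).

\bibitem[Mo]{Mo} C.~M\oe glin, \emph{Comparaison des param\`etres de Langlands et des exposants \`a l'int\'erieur d'un paquet d'Arthur}, J. Lie Theory 19 (2009).

\bibitem[NT1]{NT1} J.~Newton and J.~Thorne, \emph{Symmetric power functoriality for holomorphic modular forms, II}, Publ. Math. IH\'ES 134 (2021).

\bibitem[NT2]{NT2} J.~Newton and J.~Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).

\bibitem[Ri1]{Ri1} K.~Ribet, \emph{A modular construction of unramified $p$-extensions of $\QQ(\mu_p)$}, Invent. Math. 34 (1976).

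\bibitem[Ri2]{Ri2} K.~Ribet, \emph{On $l$-adic representations attached to modular forms II}, Glasgow Math. J. 27 (1985).

\bibitem[Sh]{Sh} G.~Shimura, \emph{Euler products and Eisenstein series}, CBMS Regional Conf. Ser. 93, 1997; see also \emph{Eisenstein series and zeta functions on symplectic groups}, Invent. Math. 119 (1995).

\bibitem[SU]{SU} C.~Skinner and E.~Urban, \emph{The Iwasawa main conjectures for $\GL_2$}, Invent. Math. 195 (2014).

\bibitem[So]{So} C.~Soul\'e, \emph{$K$-th\'eorie des anneaux d'entiers de corps de nombres et cohomologie \'etale}, Invent. Math. 55 (1979).

\bibitem[Sw]{Sw} N.~Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, preprint, 2020.

\bibitem[Ta]{Ta} N.~Takeda, \emph{Congruences between Klingen--Eisenstein series and cusp forms on $\mathrm U_{n,n}$}, arXiv:2603.08626.

\bibitem[TW]{TW} R.~Taylor and A.~Wiles, \emph{Ring-theoretic properties of certain Hecke algebras}, Ann. of Math. 141 (1995).

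\bibitem[Ur]{Ur} E.~Urban, \emph{Selmer groups and the Eisenstein--Klingen ideal}, Duke Math. J. 106 (2001).

\end{thebibliography}

\end{document}
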